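\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hof}{\mathrm{Hof}}

\title{Fragmentation Norms and Continuous Quasimorphisms on Hofer Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The group of Hamiltonian diffeomorphisms of a surface carries two basic conjugation-invariant norms, the Hofer norm and the fragmentation norm.
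On the disk and the sphere, the lower bounds for the fragmentation norm that come from Floer theory are given by $C^0$-continuous quasimorphisms that are also Hofer-Lipschitz.
We prove that the Hofer norm nevertheless gives no control on fragmentation: on every compact surface, the stable fragmentation norm is unbounded on every Hofer ball.
For this, we construct a space of $C^0$-continuous homogeneous quasimorphisms, of dimension continuum, in which no non-zero element is Hofer-continuous.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact, connected surface of area $1$, and $\Ham(\Sigma)$ its group of Hamiltonian diffeomorphisms.
There are two standard conjugation-invariant ways to measure an element $g\in\Ham(\Sigma)$.
The \emph{Hofer norm} $\|g\|_{\Hof}$ is the least energy needed to generate $g$ \cite{Hofer}.
For $0<\rho<1$, the \emph{fragmentation norm} $\|g\|_\rho$ is the least number of factors needed to write $g$ as a product of elements supported in disks of area at most $\rho$ (\cite{Banyaga}, \cite{BIP}, \cite{LeRoux}).

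On the disk and the sphere, the Hofer norm is unbounded on the elements supported in a single small disk.
This follows from the Calabi homomorphism and the Calabi quasimorphism \cite{EP}.
So the fragmentation norm does not control the Hofer norm.
The opposite comparison is tied to the $C^0$-topology by a criterion of Entov, Polterovich and Py.

\begin{thm}[\cite{EPP}]\label{Thm:EPP}
Let $\Sigma$ be orientable.
A homogeneous quasimorphism on $\Ham(\Sigma)$ is $C^0$-continuous if and only if, for some $\rho>0$, it vanishes on all elements supported in disks of area at most $\rho$.
\end{thm}

Thus, every $C^0$-continuous homogeneous quasimorphism bounds some fragmentation norm from below.
On the disk, such quasimorphisms were found in \cite{EPP}, and they are Lipschitz for the Hofer norm.
The same paper asked for examples on the sphere.
These were obtained from spectral invariants of Lagrangian links (see also \cite{PS}), and they are again Lipschitz.

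\begin{thm}[\cite{CGHMSS}]
The homogeneous quasimorphisms on $\Ham(S^2)$ that are both $C^0$-continuous and Hofer-Lipschitz form an infinite-dimensional space.
\end{thm}

This leads to the following question.

\begin{ques}\label{Ques:main}
Is the fragmentation norm bounded on a small Hofer ball?
Is every $C^0$-continuous homogeneous quasimorphism Hofer-continuous?
\end{ques}

By Theorem~\ref{Thm:EPP}, a positive answer to the first part, for all $\rho$, would imply a positive answer to the second.
Khanevsky \cite{Khanevsky} showed that many quasimorphisms built from fundamental groups and braid groups, such as those of \cite{GG}, are not Hofer-continuous.
On closed surfaces of higher genus, some of these are $C^0$-continuous \cite{EPP}, so the answer is negative there.
Those examples use the fundamental group of the surface.
To our knowledge, both parts of the question have been open for the disk and the sphere.
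We answer them for every compact surface, orientable or not.

\begin{thm}[Unboundedness on Hofer balls]\label{Thm:frag}
Let $\Sigma$ be a compact, connected surface of area $1$, and let $0<\rho<1$.
For all $\varepsilon>0$ and $M>0$, there is $g\in\Ham(\Sigma)$ such that
\[
\|g\|_{\Hof}<\varepsilon \quad\text{and}\quad \lim_{k\to\infty}\frac{\|g^k\|_\rho}{k}>M .
\]
In particular, $\|g\|_\rho>M$.
\end{thm}

This is deduced from the following.

\begin{thm}[Hofer-discontinuous quasimorphisms]\label{Thm:qm}
Let $\Sigma$ and $\rho$ be as above.
There is a family of homogeneous quasimorphisms $\phi_t:\Ham(\Sigma)\to\RR$, indexed by an open interval, with the following properties:
\begin{enumerate}
\item each $\phi_t$ is $C^0$-continuous and has defect at most $36$;
\item each $\phi_t$ vanishes on all elements supported in disks of area at most $\rho$;
\item every non-trivial finite linear combination of the $\phi_t$ is unbounded on every Hofer ball.
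\end{enumerate}
\end{thm}

The phenomenon persists for curves.
An \emph{equator} is a smooth simple closed curve that divides $S^2$ into two disks of equal area.
Both norms induce distances between equators, by minimizing over the elements that carry one equator to the other.

\begin{cor}\label{Cor:equator}
For each $0<\rho<1$, there are pairs of equators whose Hofer distance is arbitrarily small and whose distance for $\|\cdot\|_\rho$ is arbitrarily large.
\end{cor}

The proof rests on an \emph{area threshold}.
Consider a \emph{frame}, that is, a family of $n$ disjoint disks of almost equal areas that cover almost all of the surface.
We count how often the powers of a map braid the disks of some frame in a complicated way, and we use only frames whose largest disk has area in certain prescribed intervals.
Because the disks have definite area, the count is $C^0$-continuous.
Now transfer a tiny amount of area from one disk to a neighbor, so that the largest area crosses an endpoint of an interval.
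This changes the braiding map very little in the Hofer norm, but the count drops to zero.

Several ingredients come from elsewhere.
Counting quasimorphisms go back to Brooks \cite{Brooks}.
Subsurface projections are due to Masur and Minsky \cite{MM2}, and Bestvina, Bromberg and Fujiwara \cite{BBF} used them to build quasimorphisms on mapping class groups.
Lemma~\ref{Lem:Behrstock} is a version of Behrstock's inequality \cite{Behrstock}, and its proof adapts an argument of Leininger (see \cite{Mangahas}).
Bowden, Hensel and Webb \cite{BHW} brought such methods to homeomorphism groups by using actual curves in place of isotopy classes; see \cite{JiaLong} for projections in that setting.
As far as we know, the use of curves balanced with respect to area, as a source of $C^0$-continuous quasimorphisms on the sphere, is due to Jia and Webb \cite{JiaWebb}.
Our construction does not require the hyperbolicity of any graph.

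\subsection*{Organization}
Section~\ref{Sec:prelim} collects facts on the Hofer norm, quasimorphisms, and arc and curve graphs.
In Section~\ref{Sec:frames}, we introduce frames and prove the Behrstock inequality for them.
In Section~\ref{Sec:chains}, we construct the quasimorphisms.
In Section~\ref{Sec:threshold}, we evaluate them on both sides of the threshold and prove Theorems~\ref{Thm:frag} and~\ref{Thm:qm} and Corollary~\ref{Cor:equator}.

\section{Preliminaries}\label{Sec:prelim}

\subsection{Hamiltonian diffeomorphisms}
Throughout, $\Sigma$ carries a smooth area density of total area $1$, and $|X|$ denotes the area of a set $X$.
The group $\Ham(\Sigma)$ consists of the time-one maps of Hamiltonians $H_t$ that are compactly supported in the interior of $\Sigma$.
If $\Sigma$ is non-orientable, then $H_t$ is a twisted function, that is, a function on the orientation cover that is odd under the deck transformation.
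See \cite{KimMaruyama} for twisted forms and fragmentation in this case.
We put
\[
\|g\|_{\Hof}=\inf\int_0^1\max|H_t|\,dt ,\qquad d_{\Hof}(g,h)=\|gh^{-1}\|_{\Hof},
\]
where the infimum is over the Hamiltonians generating $g$.
Using the oscillation of $H_t$ instead changes the norm by a factor of at most $2$.
The distance $d_{\Hof}$ is bi-invariant.
A \emph{Hofer ball} is a set $\{g:\|g\|_{\Hof}<\varepsilon\}$ with $\varepsilon>0$.

The disks in the definition of $\|\cdot\|_\rho$ are smoothly embedded closed disks in the interior of $\Sigma$.
We use two standard facts about them.
An area-preserving diffeomorphism supported in such a disk is Hamiltonian.
Also, such a disk can be moved into the interior of any such disk of larger area by an element of $\Ham(\Sigma)$.

Let $S$ be the closed surface obtained by collapsing each boundary circle of $\Sigma$ to a point.
Let $G$ be the identity component of the group of area-preserving homeomorphisms of $S$, with the $C^0$-topology.
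The natural homomorphism $\Ham(\Sigma)\to G$ is injective and $C^0$-continuous.
Our quasimorphisms will be defined on $G$.

\subsection{Twists}
Let $\Delta$ be an oriented smooth disk in the interior of $\Sigma$, and $A$ a closed annular neighborhood of $\partial\Delta$, smoothly foliated by circles parallel to $\partial\Delta$.
For $p\in A$, let $s(p)$ be the area of the disk in $\Delta\cup A$ bounded by the circle through $p$.
The Hamiltonian flow of $s$ on $A$ has period $1$.
Choose a smooth function $b:\RR\to[0,1]$ such that $b(s)=0$ near the inner boundary of $A$ and below it, and $b(s)=1$ near the outer boundary and above it.
Move each $p\in A$ along the flow for time $b(s(p))$, and fix the points outside $A$.
We call the resulting element of $\Ham(\Sigma)$ a \emph{twist} along $\partial\Delta$.
It is a Dehn twist supported in $A$.

\begin{lem}\label{Lem:twist}
Let $R$ be a closed annular neighborhood of $\partial\Delta$.
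Let $T$ and $T'$ be twists supported in the interior of $R$, along curves isotopic in $R$ to $\partial\Delta$, and defined using the same orientation of $\Delta\cup R$.
Then $d_{\Hof}(T,T')\le 2|R|$.
\end{lem}
\begin{proof}
Take a third such twist $T''$ whose annulus lies near the outer boundary of $R$ and misses the annuli of $T$ and $T'$.
Extend the foliations defining $T$ and $T''$ to a foliation of $R$ by circles, with area function $s$.
Let $b$ and $b''$ be the functions defining $T$ and $T''$, so that $0\le b-b''\le1$.
Then $T(T'')^{-1}$ is the time-one map of
\[
H=-\int_s^\infty (b-b'')(\sigma)\,d\sigma ,
\]
extended by a constant over $\Delta\setminus R$ and by zero outside $\Delta\cup R$.
Since $|H|\le|R|$, we get $d_{\Hof}(T,T'')\le|R|$.
The same bound holds for $T'$.
\end{proof}

\subsection{Quasimorphisms}
A real function $\phi$ on a group is a \emph{quasimorphism} if its \emph{defect} $D=\sup_{g,h}|\phi(gh)-\phi(g)-\phi(h)|$ is finite.
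It is \emph{homogeneous} if $\phi(g^k)=k\phi(g)$ for all $k\in\ZZ$, and then it is invariant under conjugation.
The \emph{homogenization} $g\mapsto\lim_k\phi(g^k)/k$ of a quasimorphism is homogeneous, differs from $\phi$ by at most $D$, and has defect at most $2D$.
The first part of the next lemma is due to Shtern \cite{Shtern}.

\begin{lem}\label{Lem:continuity}
Let $\phi$ be a homogeneous quasimorphism on $G$.
\begin{enumerate}
\item If $\phi$ is bounded on a neighborhood of the identity, then it is continuous.
\item Suppose that there are $g_k,h_k\in\Ham(\Sigma)$ with $d_{\Hof}(g_k,h_k)\to0$ and $\inf_k|\phi(g_k)-\phi(h_k)|>0$.
Then $\phi$ is unbounded on every Hofer ball.
\end{enumerate}
\end{lem}
\begin{proof}
For all $N\ge1$, we have
\[
\big|\phi(g^Nh^{-N})-N(\phi(g)-\phi(h))\big|\le D .
\]
For (1), fix $N$ and let $h\to g$.
Then $g^Nh^{-N}$ tends to the identity, so $\limsup_{h\to g}|\phi(g)-\phi(h)|$ is at most a constant divided by $N$.
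For (2), bi-invariance gives $\|g_k^Nh_k^{-N}\|_{\Hof}\le N\,d_{\Hof}(g_k,h_k)$.
Choose $N$ large, and then $k$ large.
\end{proof}

\subsection{The arc and curve graph}
Let $Y$ be a surface homeomorphic to $S$ minus $n\ge6$ points.
A \emph{curve} is a topological simple closed curve, and a \emph{line} is a properly embedded copy of $\RR$.
A line in $Y$ is \emph{inessential} if it cuts off an open disk.
A curve in $Y$ is \emph{inessential} if it cuts off an open disk or an open annulus.
All other lines and curves are \emph{essential}.
In particular, a line joining two different ends of $Y$ is essential.

The \emph{arc and curve graph} $\cA(Y)$ has a vertex for each isotopy class of essential lines or curves.
Two vertices are joined by an edge of length $1$ if they have disjoint representatives.
We need only the following well-known fact.

\begin{prop}\label{Prop:unbounded}
If a finite family of essential two-sided curves fills $Y$, then the group generated by their Dehn twists has unbounded orbits in $\cA(Y)$.
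\end{prop}
\begin{proof}
Suppose that $Y$ is orientable.
The group is infinite and preserves no essential multicurve, so it contains a pseudo-Anosov class \cite{Ivanov}.
Such a class has unbounded orbits in the curve graph \cite{MM1}, which is quasi-isometric to $\cA(Y)$ \cite{MM2}.
If $Y$ is non-orientable, apply the same two results to the lifted group on the orientation cover.
Lifting preserves essentiality and disjointness, so a bounded orbit in $\cA(Y)$ would lift to a bounded orbit.
\end{proof}

\section{Frames and the Behrstock inequality}\label{Sec:frames}

In this section and the next, we fix an integer $n\ge6$.
All disks and curves in $S$ are topological, and no transversality of their intersections is assumed.

\subsection{Frames}

\begin{defn}
A \emph{frame} $F$ is a set of $n$ disjoint closed disks $D_1,\dots,D_n$ in $S$ with
\[
|D_i|>\frac1n-\frac1{10n^2}\quad\text{for all } i.
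\]
We write $\partial F=\bigcup_i\partial D_i$, and call $Y_F=S\setminus\bigcup_iD_i$ the \emph{wall} of $F$.
The \emph{area interval} of $F$ is
\[
I(F)=\Big[\max_i|D_i|,\ \max_i|D_i|+|Y_F|\Big].
\]
Two frames are \emph{transverse} if their area intervals are disjoint.
A curve in $S$ is \emph{balanced} if its complement has two components, each of area at least $2/n$.
\end{defn}

All these notions are invariant under $G$.
Since $|S|=1$, every frame satisfies
\begin{equation}\label{eq:areas}
|D_i|>\frac{0.9}{n}\quad\text{and}\quad |D_i\cup Y_F|<\frac{1.1}{n}.
\end{equation}

Let $K\subset S$ be a finite disjoint union of curves and compact arcs.
A \emph{piece} of $K$ in $Y_F$ is a component of $K\cap Y_F$ that is a curve or a line in $Y_F$.
The \emph{projection} $\pi_F(K)\subset\cA(Y_F)$ is the set of classes of the essential pieces of $K$.
When $\pi_F(K)$ and $\pi_F(K')$ are non-empty, we put
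\[
d_F(K,K')=\diam\big(\pi_F(K)\cup\pi_F(K')\big).
\]
This quantity is symmetric and satisfies the triangle inequality.
It is at most $1$ if $K$ and $K'$ are equal or disjoint, and $d_{gF}(gK,gK')=d_F(K,K')$ for $g\in G$.
A frame $E$ that appears as an argument of $\pi_F$ or $d_F$ stands for $\partial E$.

\subsection{Non-emptiness of projections}

\begin{lem}\label{Lem:inessential}
Let $F=\{D_1,\dots,D_n\}$ be a frame, and $K$ a single curve or compact arc with $\pi_F(K)=\varnothing$.
Then there is an index $i$ such that all the disks $D_l$ with $l\ne i$ lie in one component of $S\setminus(D_i\cup K)$.
\end{lem}
\begin{proof}
The set $K$ meets at most one disk of $F$, since otherwise it has a piece joining two different ends of $Y_F$.
If $K$ is an arc in $Y_F$, then any $i$ works.
If $K$ is a curve in $Y_F$, then it bounds a disk in $S$ containing at most one disk of $F$.
Take that one as $D_i$, or any $i$ if there is none.

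Otherwise, let $D_i$ be the disk that $K$ meets.
The components of $K\cap Y_F$ are lines with both ends at $D_i$, together with at most two proper rays.
Only finitely many of them leave a given neighborhood of $D_i$, so they form a locally finite family in $Y_F$.
Each line cuts off an open disk, and hence it does not separate two of the other ends of $Y_F$.
A locally finite family of disjoint separating lines separates two ends only if one of its members does.
Removing the rays disconnects nothing further.
\end{proof}

\begin{lem}\label{Lem:nonempty}
Let $F$ be a frame.
If $x$ is a balanced curve, then $\pi_F(x)\ne\varnothing$.
If $E$ is a frame transverse to $F$, then $\pi_F(E)\ne\varnothing$.
\end{lem}
\begin{proof}
If $\pi_F(x)=\varnothing$, then by Lemma~\ref{Lem:inessential} one side of $x$ is contained in some $D_i\cup Y_F$.
This contradicts \eqref{eq:areas}.

Let $E=\{E_1,\dots,E_n\}$, and suppose that $\pi_F(E)=\varnothing$.
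By Lemma~\ref{Lem:inessential}, for each $j$ there is $i(j)$ such that the disks $D_l$ with $l\ne i(j)$ lie on one side of $\partial E_j$.
By \eqref{eq:areas}, they do not fit in $E_j$.
Hence,
\[
E_j\subset D_{i(j)}\cup Y_F .
\]
By \eqref{eq:areas} again, the map $j\mapsto i(j)$ is injective, and so it is bijective.
Therefore, $D_{i(j)}$ meets no disk of $E$ other than $E_j$, that is,
\[
D_{i(j)}\subset E_j\cup Y_E .
\]
These inclusions give $\max|E_j|\le\max|D_i|+|Y_F|$ and $\max|D_i|\le\max|E_j|+|Y_E|$.
Thus, $I(E)$ meets $I(F)$.
\end{proof}

\subsection{The Behrstock inequality}

\begin{lem}[Behrstock inequality for frames]\label{Lem:Behrstock}
Let $E$ and $F$ be transverse frames, and $x$ a balanced curve.
If $d_F(E,x)\ge3$, then $d_E(F,x)\le2$.
\end{lem}
\begin{proof}
There are essential pieces $\xi$ of $x$ and $\gamma$ of some $\partial E_j$ in $Y_F$ whose classes are at distance at least $3$.
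So $\xi$ meets $\gamma$, and every essential line in $Y_F$ meets $\xi\cup\gamma$.
Write $\bar\xi$ and $\bar\gamma$ for their closures in $S$.
No component of $S\setminus(\bar\xi\cup\bar\gamma)$ meets two disks of $F$, since it would then contain a line joining two different ends of $Y_F$.
By \eqref{eq:areas}, each of these components has area less than $1.1/n$.

The set $\bar\xi$ is a curve or a compact arc, and it meets $E_j$.
Suppose that $\pi_E(\bar\xi)=\varnothing$.
Then, by Lemma~\ref{Lem:inessential}, the disks $E_l$ with $l\ne j$ lie in one component of $S\setminus(E_j\cup\bar\xi)$.
As $\bar\gamma\subset E_j$, they lie in one component of $S\setminus(\bar\xi\cup\bar\gamma)$.
This contradicts \eqref{eq:areas}.

Hence, $\bar\xi$ has an essential piece $\zeta$ in $Y_E$, which is also a piece of $x$.
It misses the interiors of the disks of $F$.
It also misses $\partial F$, except possibly at one point when the two ends of $\xi$ coincide, and in that case a small push removes the contact.
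So the class of $\zeta$ is within distance $1$ of every element of $\pi_E(F)$ and of $\pi_E(x)$.
\end{proof}

We will often use the lemma in the following form.
For transverse frames $E,F$ and balanced curves $x,y$,
\begin{equation}\label{eq:dichotomy}
d_F(x,y)\ge5\quad\Longrightarrow\quad d_E(F,x)\le2\ \text{ or }\ d_E(F,y)\le2 .
\end{equation}
Indeed, one of $d_F(E,x)$ and $d_F(E,y)$ is at least $3$.

\section{Counting along chains}\label{Sec:chains}

Fix three disjoint open intervals $J_\kappa\subset\RR$, indexed by $\kappa\in\ZZ/3$.
A frame $F$ has \emph{color} $\kappa$ if $I(F)\subset J_\kappa$.
A frame need not have a color.
Frames of different colors are transverse.

\subsection{Chains}

\begin{defn}
A \emph{chain} starting at a balanced curve $x$ is a sequence
\[
x=F_0,\ F_1,\ \dots,\ F_m,\ F_{m+1}\qquad(m\ge0)
\]
satisfying the following conditions:
\begin{itemize}
\item $F_1,\dots,F_m$ are frames, and $F_{m+1}$ is a frame or a balanced curve;
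\item any two consecutive frames are transverse;
\item for $1\le i\le m$, the \emph{angle} $d_{F_i}(F_{i-1},F_{i+1})$ at $F_i$ is at least $5$.
\end{itemize}
A term $F_i$ with $1\le i\le m$ is \emph{marked} if it has a color and its angle is at least $13$.
A subsequence of marked terms is \emph{ascending} (resp.\ \emph{descending}) if the color increases (resp.\ decreases) by $1\in\ZZ/3$ at each step.

For balanced curves $x$ and $y$, let $c(x,y)\in[0,\infty]$ be the supremum of the lengths of the ascending subsequences of all chains from $x$ to $y$.
\end{defn}

Reversing chains, we see that $c(y,x)$ is the corresponding supremum for descending subsequences.

\begin{lem}\label{Lem:split}
Let $x=F_0,\dots,F_{m+1}$ be a chain and $z$ a balanced curve.
There is $j\in\{0,\dots,m\}$ such that
\[
d_{F_i}(F_{i+1},z)\le2\ \text{ for } 1\le i<j,\qquad d_{F_i}(F_{i-1},z)\le2\ \text{ for } j<i\le m .
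\]
If $z=x$, then we can take $j=0$.
\end{lem}
\begin{proof}
Suppose that $d_{F_i}(F_{i-1},z)\le2$ for some $1\le i<m$.
Then $d_{F_i}(F_{i+1},z)\ge3$, and Lemma~\ref{Lem:Behrstock} gives $d_{F_{i+1}}(F_i,z)\le2$.
Hence, the indices with $d_{F_i}(F_{i-1},z)\le2$ form a final segment $\{j+1,\dots,m\}$.
If $z=x$, then this segment starts at $1$.
For $1\le i<j$, we have $d_{F_{i+1}}(F_i,z)\ge3$, and Lemma~\ref{Lem:Behrstock} gives $d_{F_i}(F_{i+1},z)\le2$.
\end{proof}

In particular, every chain from $x$ to a balanced curve $y$ satisfies
\begin{equation}\label{eq:ends}
d_{F_i}(F_{i-1},x)\le2\quad\text{and}\quad d_{F_i}(F_{i+1},y)\le2\qquad(1\le i\le m).
\end{equation}
So $d_F(x,y)\ge9$ for every marked term $F$.
Hence, $c(x,y)=0$ if $x$ and $y$ are equal or disjoint.

\subsection{The tripod estimate}
Fix a triple $(x,y,z)$ of balanced curves.
A \emph{leg at $x$} is a chain starting at $x$ such that
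\[
d_{F_i}(F_{i+1},y)\le2\quad\text{and}\quad d_{F_i}(F_{i+1},z)\le2\qquad(1\le i\le m).
\]
Let $p^+(x)$ (resp.\ $p^-(x)$) be the supremum of the lengths of the ascending (resp.\ descending) subsequences of all legs at $x$.
Define legs at $y$ and $z$, and the quantities $p^\pm(y)$ and $p^\pm(z)$, by permuting the three curves.

\begin{prop}[Tripod estimate]\label{Prop:tripod}
We have
\[
p^+(x)+p^-(y)-5\ \le\ c(x,y)\ \le\ p^+(x)+p^-(y)+1 ,
\]
and likewise for the other ordered pairs from the triple.
\end{prop}
\begin{proof}
Take a chain from $x$ to $y$, and let $j$ be given by Lemma~\ref{Lem:split} for $z$.
By \eqref{eq:ends}, the sequence $F_{m+1},F_m,\dots,F_j$ is a leg at $y$.
If $j\ge1$, then $F_0,\dots,F_j$ is a leg at $x$.
Every marked term other than $F_j$ is a marked term of one of these legs.
This gives the upper bound.

For the lower bound, take an ascending subsequence of length $a$ in a leg at $x$, and a descending subsequence of length $b$ in a leg at $y$.
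We show that $c(x,y)\ge a+b-5$.

First, assume that $a\ge3$ and $b\ge1$.
Let $E$ be the last term of the descending subsequence.
Drop at most two terms from the end of the ascending subsequence, so that its last term $F$ has color one less than the color of $E$.
Then $E$ and $F$ are transverse.
Let $F^-$ and $F^+$ be the terms before and after $F$ in its leg, and define $E^-$ and $E^+$ in the same way.

We have $d_E(E^-,y)\le2$ by Lemma~\ref{Lem:split}, and $d_E(E^+,z)\le2$ by the definition of a leg.
Since $E$ is marked, $d_E(y,z)\ge9$.
By \eqref{eq:dichotomy}, one of $d_F(E,y)$ and $d_F(E,z)$ is at most $2$.
In both cases, $d_F(E,F^+)\le4$, and so $d_F(F^-,E)\ge9$.
By symmetry, $d_E(F,E^-)\ge9$.
Therefore,
\[
x,\ \dots,\ F^-,\ F,\ E,\ E^-,\ \dots,\ y
\]
is a chain, in which only the angles at $F$ and $E$ have changed.
The two subsequences combine into a sequence of at least $a+b-2$ terms whose color increases by $1$ at each step.
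Delete three consecutive terms including $F$ and $E$, or just these two if there are no others.
What remains is an ascending subsequence of length at least $a+b-5$.

If $a\le2$ and $b\ge1$, then $x,E,E^-,\dots,y$ is a chain, since $d_E(E^+,x)\le2$.
It shows that $c(x,y)\ge b-1\ge a+b-5$.
If $b=0$, then the same argument with the leg at $x$ gives $c(x,y)\ge a-1$.
\end{proof}

The proposition gives $p^+(x)\le c(x,z)+5$ and $p^-(y)\le c(z,y)+5$.
Hence,
\begin{equation}\label{eq:triangle}
c(x,y)\le c(x,z)+c(z,y)+11 .
\end{equation}
Whenever both terms are finite, we put
\[
\Phi(x,y)=c(x,y)-c(y,x).
\]
Suppose that $c$ is finite on all pairs from the triple, and write $u=p^+-p^-$.
Then Proposition~\ref{Prop:tripod} gives $|\Phi(x,y)-u(x)+u(y)|\le6$, and likewise for the other pairs.
Therefore,
\begin{equation}\label{eq:cocycle}
|\Phi(x,y)+\Phi(y,z)-\Phi(x,z)|\le18 .
\end{equation}

\subsection{The quasimorphism}

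\begin{prop}\label{Prop:phi}
Let $x$ be a balanced curve that is disjoint from some other balanced curve.
Then
\[
\phi(g)=\lim_{N\to\infty}\frac{\Phi(x,g^Nx)}{N}
\]
defines a continuous homogeneous quasimorphism on $G$ of defect at most $36$.
It vanishes on the stabilizer of $x$, and on the stabilizer of each balanced curve disjoint from $x$.
\end{prop}
\begin{proof}
Let $x'$ be a balanced curve disjoint from $x$.
The set $U=\{g\in G: gx\cap x'=\varnothing\}$ is a neighborhood of the identity.
By \eqref{eq:triangle}, both $c(x,gx)$ and $c(gx,x)$ are at most $11$ for $g\in U$.
The connected group $G$ is generated by $U$, and $c$ is $G$-invariant.
So \eqref{eq:triangle} shows that $c$ is finite on all pairs of curves from the orbits of $x$ and $x'$.

By \eqref{eq:cocycle}, the function $g\mapsto\Phi(x,gx)$ is a quasimorphism of defect at most $18$, and $\phi$ is its homogenization.
It is bounded on $U$, so $\phi$ is continuous by Lemma~\ref{Lem:continuity}.
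Clearly, $\phi(g)=0$ if $gx=x$.
If $gx'=x'$, then all powers of $g$ lie in $U$, and again $\phi(g)=0$.
\end{proof}

\section{The area threshold}\label{Sec:threshold}

\subsection{Values on both sides of the threshold}
We keep the notation of Proposition~\ref{Prop:phi}.

\begin{lem}[Threshold lemma]\label{Lem:threshold}
For $\kappa\in\ZZ/3$, let $F^\kappa$ be a frame whose wall contains $x$, and let $f_\kappa\in G$ preserve $F^\kappa$ and satisfy
\[
d_{F^\kappa}(x,f_\kappa x)\ge15 .
\]
Assume that $F^1$ and $F^2$ have colors $1$ and $2$, respectively, and put $\psi=f_0f_1f_2$.
\begin{enumerate}
\item If $F^0$ has color $0$, then $\phi(\psi)=3/2$.
\item If $I(F^0)$ is disjoint from $J_0\cup J_1\cup J_2$, then $\phi(\psi)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $N\ge1$, and put $y=\psi^Nx$.
Reading the indices of $f_i$ and $F^i$ modulo $3$, define
\[
g_i=f_0f_1\cdots f_{i-1},\qquad x_i=g_ix\quad(0\le i\le3N),\qquad Z_i=g_iF^i\quad(0\le i<3N).
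\]
Then $x_0=x$ and $x_{3N}=y$.
The wall of $Z_i$ contains both $x_i$ and $x_{i+1}$, and $d_{Z_i}(x_i,x_{i+1})\ge15$.
Since $\partial Z_{i-1}$ misses $x_i$ and $\partial Z_{i+1}$ misses $x_{i+1}$, the sequence
\begin{equation}\label{eq:standard}
x,\ Z_0,\ Z_1,\ \dots,\ Z_{3N-1},\ y
\end{equation}
is a chain with all angles at least $13$.
By \eqref{eq:ends}, $d_{Z_i}(x,y)\ge9$ for all $i$.

Now consider an arbitrary chain from $x$ to $y$, and a marked term $E$ of color $\kappa$.
Call $x_i$ \emph{early} for $E$ if $d_E(x,x_i)\le3$, and \emph{late} for $E$ if $d_E(x_i,y)\le3$.
No curve is both, since $d_E(x,y)\ge9$.
If $Z_i$ is transverse to $E$, then \eqref{eq:dichotomy} shows that $x_i$ and $x_{i+1}$ are both early or both late.
This applies to every $i\not\equiv\kappa$, and in case~(2) with $\kappa=0$ it applies to every $i$.
Also, $x_0$ is early and $x_{3N}$ is late.

In case~(2), it follows that no marked term has color $0$.
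So $c(x,y)$ and $c(y,x)$ are at most $2$ for every $N$, and $\phi(\psi)=0$.

In case~(1), it follows that each $x_i$ is early or late for $E$.
Let $q(E)\in\{0,\dots,3N-1\}$ be the least $i$ such that $x_{i+1}$ is late.
Then $q(E)\equiv\kappa\pmod 3$.
We claim that $q(E)\le q(E')$ whenever $E$ precedes another marked term $E'$ in the chain.
Otherwise, the curve $z=x_{q(E')+1}$ is early for $E$ and late for $E'$.
By Lemma~\ref{Lem:split} and \eqref{eq:ends}, we have $d_E(z,y)\le4$ or $d_{E'}(x,z)\le4$.
Then $d_E(x,y)\le7$ or $d_{E'}(x,y)\le7$, which is a contradiction.

Thus, $q$ increases by at least $1$ at each step of an ascending subsequence, and by at least $2$ at each step of a descending one.
Hence,
\[
c(x,y)\le3N\quad\text{and}\quad c(y,x)\le\lceil 3N/2\rceil .
\]
The chain \eqref{eq:standard} attains both bounds, with the subsequences $Z_0,Z_1,Z_2,\dots$ and $Z_0,Z_2,Z_4,\dots$.
Therefore, $\Phi(x,\psi^Nx)=\lfloor3N/2\rfloor$, and $\phi(\psi)=3/2$.
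\end{proof}

\subsection{Transferring area between two faces}
Fix $0<\rho<1$.
We now choose $n$, the curve $x$, and the frames.

\begin{const}[The graphs $\Theta_a$]\label{Const:graph}
Choose oriented smooth disks $\Delta_0,\dots,\Delta_r$ in the interior of $\Sigma$ whose boundaries are in general position.
We require that the union $\Theta$ of these boundaries is connected, and that the components of $S\setminus\Theta$, called \emph{faces}, are open disks.
For example, take thin neighborhoods of the edges of a triangulation of $S$ whose $1$-skeleton avoids the collapsed points.
By adding small circles that cross an edge of $\Theta$, we arrange that at least three faces lie on each side of
\[
x=\partial\Delta_0 ,
\]
and that the proportion of faces lying in $\Delta_0$ exceeds both $\rho$ and $1/2$.
Let $n\ge6$ be the number of faces.
By Moser's theorem, after moving $\Theta$ by a diffeomorphism of $\Sigma$, every face has area $1/n$.
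Then $|\Delta_0|>\max\{\rho,1/2\}$, and $x$ and its nearby parallel curves are balanced.

Pick an edge of $\Theta$ inside $\Delta_0$.
It lies on a separating curve, so two different faces are adjacent to it.
Put $\delta=1/(40n^2)$.
By pushing the interior of this edge into one of the two faces, we obtain an isotopy of graphs $\Theta_a$, $0\le a\le3\delta$, with $\Theta_0=\Theta$.
We parametrize it so that these two faces have areas $1/n+a$ and $1/n-a$.
The other faces and the curve $x$ do not move.
We write $c_0(a),\dots,c_r(a)$ for the smooth curves that make up $\Theta_a$.
\end{const}

Let $Y$ be the surface obtained from $S$ by removing one point from each face of $\Theta$.
Since every face is a once-punctured disk in $Y$, the curves $c_i(0)$ are essential, have no bigons, and fill $Y$.
By Proposition~\ref{Prop:unbounded}, there is a word $W$ in their Dehn twists that moves the vertex $x$ of $\cA(Y)$ by at least $15$.
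We fix $W$ from now on, and denote its length by $\ell$.

\begin{const}[Thin frames and their maps]\label{Const:frame}
Let $0<a<3\delta$.
Choose a closed disk in each face of $\Theta_a$, so that the complement of these disks has very small area.
They form a frame $F$, which we call a \emph{thin frame} on $\Theta_a$.
Its wall contains $\Theta_a$.
Its area interval contains $1/n+a$, and can be made as short as we like.

Choose a twist $T_i$ along each $c_i(a)$, supported in a thin annulus in $Y_F$, and put
\[
f_F=W(T_0,\dots,T_r)\in\Ham(\Sigma).
\]
Then $f_F$ preserves $F$.
There is a homeomorphism $Y\to Y_F$ that carries each $c_i(0)$ to $c_i(a)$ and respects the directions of the twists.
Hence, $d_F(x,f_Fx)\ge15$.
\end{const}

The point of fixing $W$ first is the following estimate, which holds however thin the frames are.

\begin{lem}\label{Lem:Hofer}
Let $0<t<3\delta$ and $\varepsilon>0$.
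Let $F$ and $F'$ be thin frames on $\Theta_a$ and $\Theta_{a'}$.
If $a$ and $a'$ are close enough to $t$, then the twists can be chosen so that $d_{\Hof}(f_F,f_{F'})\le2\ell\varepsilon$.
\end{lem}
\begin{proof}
Take an annular neighborhood $R_i$ of $c_i(t)$ of area at most $\varepsilon$.
For $a$ and $a'$ close to $t$, the curves $c_i(a)$ and $c_i(a')$ lie in the interior of $R_i$ and are isotopic there to $c_i(t)$.
Choose the twists $T_i$ and $T_i'$ with supports in the interior of $R_i$.
By Lemma~\ref{Lem:twist}, $d_{\Hof}(T_i,T_i')\le2\varepsilon$.
Replace the letters of $W$ one at a time, and use bi-invariance.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{Thm:qm}]
For $0<t<\delta$, let $\phi_t$ be the quasimorphism of Proposition~\ref{Prop:phi} for the curve $x$ and the intervals
\[
J_0=\Big(\frac1n+t,\frac1n+\delta\Big),\quad
J_1=\Big(\frac1n+\delta,\frac1n+2\delta\Big),\quad
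J_2=\Big(\frac1n+2\delta,\frac1n+3\delta\Big).
\]
That proposition gives~(1).
An element supported in a disk of area at most $\rho$ is conjugate in $\Ham(\Sigma)$ to one supported in $\Delta_0$, which fixes $x$.
This gives~(2).

For~(3), let $\phi=\sum_{k=1}^m\lambda_k\phi_{t_k}$, where the $t_k$ are distinct and $\lambda_1\ne0$.
Fix thin frames $F^1$ on $\Theta_{3\delta/2}$ and $F^2$ on $\Theta_{5\delta/2}$ with $I(F^1)\subset J_1$ and $I(F^2)\subset J_2$.
Take $0<a'<t_1<a<\delta$ so close to $t_1$ that $[a',a]$ contains no other $t_k$.
Choose thin frames $F$ on $\Theta_a$ and $F'$ on $\Theta_{a'}$ whose area intervals contain neither $1/n+\delta$ nor any of the points $1/n+t_k$.
Put
\[
\psi=f_Ff_{F^1}f_{F^2}\quad\text{and}\quad\psi'=f_{F'}f_{F^1}f_{F^2}.
\]
By Lemma~\ref{Lem:threshold}, $\phi_{t_k}(\psi)$ equals $3/2$ if $t_k<a$, and $0$ if $t_k>a$.
The same holds for $\psi'$ and $a'$.
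Therefore,
\[
\phi(\psi)-\phi(\psi')=\tfrac32\lambda_1 .
\]
On the other hand, $d_{\Hof}(\psi,\psi')=d_{\Hof}(f_F,f_{F'})$, and this can be made arbitrarily small by Lemma~\ref{Lem:Hofer}.
By Lemma~\ref{Lem:continuity}, $\phi$ is unbounded on every Hofer ball.
\end{proof}

\begin{rmk}
The jump from $\psi'$ to $\psi$ is consistent with $C^0$-continuity.
The walls are taken thin compared with the area that is transferred, so the twists along $c_i(a)$ and $c_i(a')$ need not be $C^0$-close.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{Thm:frag}]
Fix $t$.
By (1) and (2) of Theorem~\ref{Thm:qm}, we have $|\phi_t(g)|\le36\|g\|_\rho$ for every $g\in\Ham(\Sigma)$.
Applying this to the powers of $g$, we obtain
\[
\|g\|_\rho\ \ge\ \lim_{k\to\infty}\frac{\|g^k\|_\rho}{k}\ \ge\ \frac{|\phi_t(g)|}{36}.
\]
By (3), the right-hand side is unbounded on every Hofer ball.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:equator}]
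Let $\Sigma=S^2$.
Since $|\Delta_0|>1/2$, the interior of $\Delta_0$ contains an equator $L$.
It is balanced and disjoint from $x$, so $\phi_t$ vanishes on its stabilizer by Proposition~\ref{Prop:phi}.
Take $g$ with $\|g\|_{\Hof}$ small and $|\phi_t(g)|$ large.
The Hofer distance from $L$ to $gL$ is at most $\|g\|_{\Hof}$.
If $hL=gL$, then $\phi_t(g^{-1}h)=0$, and hence
\[
36\|h\|_\rho\ \ge\ |\phi_t(h)|\ \ge\ |\phi_t(g)|-36 .\qedhere
\]
\end{proof}

\begin{thebibliography}{CGHMSS22}

\bibitem[Ban78]{Banyaga}
A.~Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. \textbf{53} (1978), 174--227.

\bibitem[BBF16]{BBF}
M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Stable commutator length on mapping class groups}, Ann. Inst. Fourier \textbf{66} (2016), 871--898.

\bibitem[Beh06]{Behrstock}
J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006), 1523--1578.

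\bibitem[BHW22]{BHW}
J.~Bowden, S.~Hensel, and R.~Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. \textbf{35} (2022), 211--231.

\bibitem[BIP08]{BIP}
D.~Burago, S.~Ivanov, and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, in: Groups of diffeomorphisms, Adv. Stud. Pure Math. \textbf{52} (2008), 221--250.

\bibitem[Bro81]{Brooks}
R.~Brooks, \emph{Some remarks on bounded cohomology}, in: Riemann surfaces and related topics, Ann. of Math. Stud. \textbf{97} (1981), 53--63.

\bibitem[CGHMSS22]{CGHMSS}
D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini, and I.~Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi \textbf{10} (2022), e27.

\bibitem[EP03]{EP}
M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), no.~30, 1635--1676.

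\bibitem[EPP12]{EPP}
M.~Entov, L.~Polterovich, and P.~Py, \emph{On continuity of quasimorphisms for symplectic maps}, with an appendix by M.~Khanevsky, in: Perspectives in analysis, geometry, and topology, Progr. Math. \textbf{296} (2012), 169--197.

\bibitem[GG04]{GG}
J.-M.~Gambaudo and \'E.~Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1591--1617.

\bibitem[Hof90]{Hofer}
H.~Hofer, \emph{On the topological properties of symplectic maps}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 25--38.

\bibitem[Iva92]{Ivanov}
N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc., 1992.

\bibitem[JL26]{JiaLong}
Y.~Jia and Y.~Long, \emph{Fine projection complex and subsurface homeomorphisms with positive stable commutator length}, arXiv:2604.12974.

\bibitem[JW]{JiaWebb}
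Y.~Jia and R.~Webb, preprint on balanced curves and area-preserving homeomorphisms of the sphere (cited from memory; no result of it is used here).

\bibitem[Kha19]{Khanevsky}
M.~Khanevsky, \emph{Quasimorphisms on surfaces and continuity in the Hofer norm}, arXiv:1906.08429.

\bibitem[KM25]{KimMaruyama}
K.~Kim and S.~Maruyama, \emph{The Euler class and flux homomorphisms under non-orientability}, arXiv:2508.12874.

\bibitem[LR10]{LeRoux}
F.~Le~Roux, \emph{Simplicity of $\mathrm{Homeo}(\mathbb{D}^2,\partial\mathbb{D}^2,\mathrm{Area})$ and fragmentation of symplectic diffeomorphisms}, J. Symplectic Geom. \textbf{8} (2010), 73--93.

\bibitem[Man10]{Mangahas}
J.~Mangahas, \emph{Uniform uniform exponential growth of subgroups of the mapping class group}, Geom. Funct. Anal. \textbf{19} (2010), 1468--1480.

\bibitem[MM99]{MM1}
H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

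\bibitem[MM00]{MM2}
H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem[PS23]{PS}
L.~Polterovich and E.~Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. \textbf{159} (2023), 2483--2520.

\bibitem[Sht01]{Shtern}
A.~I.~Shtern, \emph{Remarks on pseudocharacters and the real continuous bounded cohomology of connected locally compact groups}, Ann. Global Anal. Geom. \textbf{20} (2001), 199--221.

\end{thebibliography}

\end{document}
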